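\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\providecommand{\R}{\mathbb{R}}
\providecommand{\N}{\mathbb{N}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\PP}{\mathbb{P}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\begin{document}

\title{Finite-time blow-up for a rigid body immersed in an incompressible perfect fluid. Explosion en temps fini pour un solide plong\'e dans un fluide parfait incompressible.}
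\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the system formed by a rigid body and a perfect fluid inside a smooth bounded container of $\R^3$. When the boundaries are analytic, its motion is known to be analytic for as long as the solution is classical. We prove that this can end in finite time, far from any collision, whatever the shapes of the container and of the body. Any smooth initial state can be modified, by a $C^\infty$ perturbation which is arbitrarily small in $C^{0,\beta}$, $\beta<1$, so that the vorticity blows up in an arbitrarily short time. No symmetry is used. Nevertheless the motion of the body and the trajectories of all the fluid particles remain $C^\infty$ up to and including the singular time.
\\ \\
On \'etudie le syst\`eme form\'e d'un solide et d'un fluide parfait dans un domaine born\'e r\'egulier de $\R^3$. On d\'emontre que, quelles que soient les formes du domaine et du solide, tout \'etat initial r\'egulier peut \^etre modifi\'e, par une perturbation $C^\infty$ arbitrairement petite dans $C^{0,\beta}$, $\beta<1$, de sorte que le tourbillon explose en un temps arbitrairement court, loin de toute collision. Aucune sym\'etrie n'est utilis\'ee. Le mouvement du solide et les trajectoires de toutes les particules de fluide restent pourtant $C^\infty$ jusqu'\`a l'instant singulier inclus.
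\end{abstract}

\section{Introduction}

This paper deals with the lifespan of the classical solutions for a rigid body moving in a perfect fluid, and with what is left of their regularity when this lifespan is reached. The method applies equally when there is no body, and we begin with that simpler situation.

\subsection{Blow-up for a perfect fluid in a bounded domain}

Let $\Omega\subset\R^3$ be a bounded connected open set with $C^\infty$ boundary and outward unit normal $n$. The Euler equations are
\begin{equation}\label{Euler}
\partial_t u+(u\cdot\nabla)u+\nabla p=0,\quad \div u=0 \ \text{ in }\Omega,\qquad u\cdot n=0\ \text{ on }\partial\Omega .
\end{equation}
We denote by $\Phi$ the flow of $u$. By the works of Chemin, Serfati, Gamblin, Kato and Glass--Sueur--Takahashi (see \cite{Kato,GST} and their references), the flow of a classical solution is smooth in time, and is analytic if $\partial\Omega$ is. Our first result shows that classical solutions break down in every domain, and that smoothness in time can survive the breakdown.

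\begin{Theorem}\label{T1}
Let $\bar u$ be a $C^\infty$ solution of \eqref{Euler} on some time interval $[0,\bar T]$, and let $x_*\in\Omega$ satisfy $\nabla\bar u(0,x_*)\neq0$. Let $\beta\in(0,1)$ and $\kappa>0$. There exist $T_*\in(0,\kappa)$ and a solution $u\in C^\infty([0,T_*)\times\overline\Omega)$ of \eqref{Euler} such that
\[
\|u(0)-\bar u(0)\|_{C^{0,\beta}(\Omega)}\leq\kappa,\qquad \limsup_{t\to T_*}|\curl u(t,\Phi(t,x_*))|=+\infty .
\]
Moreover $\Phi\in C^\infty([0,T_*];C^{0,\beta'}(\Omega))$ for all $\beta'<1$, and $\Phi$ is $C^\infty$ on $[0,T_*]\times(\overline\Omega\setminus\{x_*\})$.
\end{Theorem}

\begin{Remark}\rm
Blow-up in $\R^3$ was obtained for $C^{1,\beta}$ velocities by Elgindi \cite{Elgindi}, see also \cite{EGM,CMZ}. For smooth data, Chen and Hou \cite{ChenHou} gave a computer-assisted proof for axisymmetric flows in a cylinder. Blow-up from smooth data in $\R^3$ was announced in 2026 by OpenAI \cite{OpenAI}; see also \cite{Axi} for axisymmetric flows with swirl. To our knowledge, the earlier constructions concern particular domains and symmetry classes, and none includes a moving body.
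\end{Remark}

\begin{Remark}\label{Credit}\rm
The amplification mechanism used here is not new. Cascades of vorticity layers, each amplified by the preceding ones, are due to C\'ordoba and Mart\'inez-Zoroa \cite{CM}, and the equations for short waves go back to \cite{CC,FV,LH}. Three ideas come from \cite{OpenAI}, which we describe from memory: the iteration of oscillating shears, including the model equation behind \eqref{Riccati}; the asymmetric profile which preserves an upper bound on the Hessian of the pressure; and the use of this bound to solve linearized equations with conditions at both ends of the time interval. The same bound appears in Brenier's least action criterion \cite{Brenier}. No statement of these works is used below.

Our contributions are the two-point estimates up to the boundary for the coupled system, the construction around an arbitrary solution, and the regularity at $T_*$. We also work only with approximate solutions, which removes any need for Gevrey estimates or for a nonlinear stability theorem.
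\end{Remark}

\subsection{Blow-up for a rigid body immersed in a perfect fluid}

We now place in $\Omega$ a rigid body. It initially occupies a compact connected set $\cS_0\subset\Omega$, the closure of an open set with $C^\infty$ boundary, and has a positive density $\rho_{\cS_0}\in L^\infty(\cS_0)$. We assume that $\cF_0:=\Omega\setminus\cS_0$ is connected. At time $t$ the body occupies $\cS(t)$ and the fluid, of density $1$, occupies $\cF(t):=\Omega\setminus\cS(t)$. The velocity of the body is $v=\ell+r\wedge(x-x_B)$, where $x_B$ is the center of mass and $\ell=x_B'$. With $m$ the mass, $\mathcal J(t)$ the inertia matrix and $n$ the normal pointing out of the fluid, the system is
\begin{gather}
\partial_t u+(u\cdot\nabla)u+\nabla p=0,\quad \div u=0\quad\text{in }\cF(t),\label{S1}\\
u\cdot n=0\ \text{ on }\partial\Omega,\qquad u\cdot n=v\cdot n\ \text{ on }\partial\cS(t),\label{S2}\\
m\ell'=\int_{\partial\cS(t)}p\,n\,d\Gamma,\qquad (\mathcal Jr)'=\int_{\partial\cS(t)}(x-x_B)\wedge p\,n\,d\Gamma .\label{S3}
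\end{gather}
Initial data $(\ell_0,r_0,u_0)$ are always supposed to satisfy $\div u_0=0$ and \eqref{S2}. We denote by $\Phi^\cS(t)\in SE(3)$ and $\Phi^\cF(t,\cdot)$ the flows of $v$ and of $u$. Local well-posedness in Sobolev spaces is due to Houot, San Martin and Tucsnak \cite{HST}. In H\"older spaces one has the following.

\begin{Theorem}[Glass, Sueur and Takahashi \cite{GST}]\label{TGST}
Let $\lambda\in\N$ and $\beta\in(0,1)$. For data with $u_0\in C^{\lambda+1,\beta}(\cF_0)$, the system \eqref{S1}--\eqref{S3} has a unique local solution with $u$ bounded in $C^{\lambda+1,\beta}(\cF(t))$. If $\partial\Omega$ and $\partial\cS_0$ are analytic, then $(\Phi^\cS,\Phi^\cF)$ is an analytic function of time with values in $SE(3)\times C^{\lambda+1,\beta}(\cF_0)$.
\end{Theorem}

This describes the motion until a collision occurs or the solution stops being classical. Our main result is that the second alternative occurs, in every geometry and close to every state.

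\begin{Theorem}\label{Main}
Let $(\bar\ell,\bar r,\bar u)$ be a $C^\infty$ solution of \eqref{S1}--\eqref{S3} on some interval $[0,\bar T]$, and let $x_*\in\cF_0$ satisfy $\nabla\bar u(0,x_*)\ne0$. Let $\beta\in(0,1)$, $j_0\in\N$ and $\kappa>0$. There exist $T_*\in(0,\kappa)$ and a $C^\infty$ solution $(\ell,r,u)$ on $[0,T_*)$, with the same initial position of the body, such that the following holds.
\begin{enumerate}
\item[(i)] $\|u(0)-\bar u(0)\|_{C^{0,\beta}(\cF_0)}+|\ell(0)-\bar\ell(0)|+|r(0)-\bar r(0)|\leq\kappa$.
\item[(ii)] The body stays in a fixed compact subset of $\Omega$, and
\[
\limsup_{t\to T_*}|\curl u(t,\Phi^\cF(t,x_*))|=+\infty .
\]
\item[(iii)] For every $\beta'<1$,
\[
(\Phi^\cS,\Phi^\cF)\in C^\infty\big([0,T_*];SE(3)\times C^{0,\beta'}(\cF_0)\big).
\]
Moreover $\Phi^\cF$ is $C^\infty$ on $[0,T_*]\times(\overline{\cF_0}\setminus\{x_*\})$, and $\Phi^\cS$ is within $\kappa$ of $\bar\Phi^\cS$ in $C^{j_0}([0,T_*])$.
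\end{enumerate}
\end{Theorem}

By uniqueness, $T_*$ is the lifespan of the solution in each of the classes of Theorem \ref{TGST}.

\begin{Corollary}\label{Cor}
Let $\beta\in(0,1)$ and $\kappa>0$. The $C^\infty$ data whose solution blows up before time $\kappa$, without collision, are dense among the $C^\infty$ data for the norm of $\R^6\times C^{0,\beta}(\cF_0)$. Furthermore, every $C^\infty$ neighborhood of the state of rest contains data whose solution blows up in finite time, without collision.
\end{Corollary}

\begin{Remark}\rm
In (i), the norm $C^{0,\beta}$ cannot be replaced by $C^{1,\beta}$, since the existence time given in \cite{GST} is bounded below on bounded sets of $C^{1,\beta}$ data.
\end{Remark}

\begin{Remark}\rm
By (iii), no derivative of the motion of the body reveals the approaching singularity. This may be compared with Isett's theorem \cite{Isett} on the trajectories of periodic H\"older flows. We do not know whether the motion of the body is analytic at $T_*$, nor whether it is singular for some other solutions.
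\end{Remark}

The paper is organized as follows. Section \ref{Skeleton} reduces Theorem \ref{Main} to two propositions. Section \ref{Formal} gathers the algebraic identities that they require, and Section \ref{Proofs} proves them. Corollary \ref{Cor} is proved in Section \ref{SecCor}. The proof of Theorem \ref{T1} is that of Theorem \ref{Main}, with the variables of the body deleted.

\section{Skeleton of the proof of Theorem \ref{Main}}\label{Skeleton}

The solution will be a limit of approximate solutions. Each of them has a thin layer of large shear around the particle issued from $x_*$. Such a layer amplifies some oscillations of much shorter wavelength. We add one of them with a negligible initial amplitude, and it grows into a thinner and stronger layer. These layers are very unstable, so the errors cannot be corrected through a Cauchy problem. We correct them through a boundary value problem in time, which costs only powers of the norms.

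\subsection{Paths and residuals}

We take $x_*=0$. Choose a linear parametrization $q\in\R^6\mapsto\curl\psi_q$ of the rigid velocity fields, and a cut-off $\chi_\cS$ equal to $1$ near $\cS_0$, with support in a compact set $\mathcal K\subset\Omega\setminus\{0\}$. Let $\Psi_q$ be the time-one flow of $\curl(\chi_\cS\psi_q)$. It preserves volume and is the identity outside $\mathcal K$. For $|q|\leq q_0$, with $q_0$ small, it is rigid near $\cS_0$, and $q\mapsto\Psi_q|_{\cS_0}$ is a chart of $SE(3)$. Fix $d_0>0$ with $\overline B(0,2d_0)\subset\Omega\setminus\mathcal K$.

A \emph{path} on $[0,T]$ is a smooth pair $(q(t),\Xi(t,a))$, where $|q|<q_0$, each $\Xi(t)$ is a volume-preserving diffeomorphism of $\overline{\cF_0}$, and $(q,\Xi)(0)=(0,\Id)$. On $\cS_0$ we put $\Xi=\Id$. We set
\[
X:=\Psi_q\circ\Xi,\qquad Y:=\nabla X,\qquad L:=Y_tY^{-1},\qquad H:=Y_{tt}Y^{-1},
\]
and we also call $X$ the path. For a solution, $L=\nabla u\circ X$ and $H=-\nabla^2p\circ X$. Let $\rho:=\rho_{\cS_0}$ on $\cS_0$ and $\rho:=1$ on $\cF_0$. Let $\PP$ be the orthogonal projection of $L^2(\cF_0)$ onto the space $\mathcal H$ of divergence-free fields tangent to $\partial\cF_0$. The \emph{residual} of the path is $R=(R^\cF,R^\cS)$, where
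\[
R^\cF:=\PP(Y^TX_{tt}),\qquad R^\cS:=\int_\Omega\rho\;\partial_q\Psi_q(\Xi)^TX_{tt}\,da .
\]

\begin{Lemma}\label{LemRes}
A path is the flow of a solution of \eqref{S1}--\eqref{S3} if and only if $R=0$.
\end{Lemma}
\begin{proof}
Incompressibility and \eqref{S2} hold for every path. The condition $R^\cF=0$ means that $Y^TX_{tt}=-\nabla(p\circ X)$ for some $p$, which is \eqref{S1}. The fields $\lambda_i:=\partial_{q_i}\Psi_q\circ\Psi_q^{-1}$ are divergence-free, vanish near $\partial\Omega$, and restrict on $\cS(t)$ to a basis of the rigid fields. The fluid contributes $-\int_{\partial\cS(t)}p\,\lambda_i\cdot n\,d\Gamma$ to $R_i^\cS$. Hence $R^\cS=0$ is \eqref{S3}.
\end{proof}

\subsection{Parameters and estimates}

We write $D^j$ for any derivative of order $j$ with respect to all the variables, time included.

\begin{Definition}
A path has \emph{type} $(N,J,K,\Gamma)$ if
\begin{enumerate}
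\item[(P1)] $|D^jq|+|D^j\Xi|\leq\Gamma_jN^j$ for all $j\geq1$, where $(\Gamma_j)$ is nondecreasing and $\Gamma_1\geq1$;
\item[(P2)] $|X_t|+|X_{tt}|\leq K$ in $\Omega$; $\ |Y|+|Y_t|+|Y_{tt}|\leq K$ in $\cF_0\setminus B(0,d_0)$; and
\[
Hy\cdot y\geq-K|y|^2\quad\text{in }\cF_0,\ \text{ for all }y\in\R^3;
\]
\item[(P3)] the $L^2$ norm of $R$, in time and space, is at most $N^{-5J}$.
\end{enumerate}
\end{Definition}

For short times the given solution defines a path $X_0$. It has type $(N,J,K_0,\Gamma^0)$ for some $K_0,\Gamma^0$ and for all $N,J\geq1$. All our paths will satisfy
\begin{equation}\label{standing}
K\leq K_0+1,\qquad \Gamma_j\leq\Gamma^0_j\prod_{n\geq1}\max(1,2^{-n}B_j),\qquad T_0/2\leq T\leq T_0 .
\end{equation}
The nondecreasing constants $B_j$ are defined in Section \ref{ProofAdd} and depend only on the geometry and on $T_0$. The time $T_0<\min(1,\kappa)$ is small, depending only on $X_0$, $K_0$, the geometry and $\rho$. In particular (P2) forces $|q|\leq q_0/2$, and the particles with $|a|\leq d_0$ stay in $B(0,3d_0/2)$, away from $\mathcal K$.

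To $N$ and to the integer $J$ we associate
\[
A_+:=N^{\alpha},\qquad \Lambda:=N^{2\alpha},\qquad \eps:=N^{-J},\qquad N_+:=N^{24J}.
\]
These are the new shear, the inverse size of the new wave packet, its wavelength, and the next value of $N$. We use the following conventions.
\begin{itemize}
\item The letter $C$ denotes absolute constants. The exponents $C$ of $N$ that occur below do not depend on $\alpha$. We first fix $\alpha$ so large that $N^C\leq A_+^{1/100}$ for all of them. We then take $J\geq J_0\geq\alpha$, with $J_0$ so large that $\Lambda^C\leq\eps^{-1/100}$ for all the exponents $C$ of $\Lambda$.
\item The signs $\lesssim$ and $O(\cdot)$ hide constants which may depend on the fixed data, on the bounds in \eqref{standing}, on $J$ and on the order of differentiation, but never on $N$ or on the parameter $M$ introduced below.
\item All statements hold for $N$ and $M$ larger than a threshold $N_*(J)$. Finitely many hidden constants can thus be absorbed by a power of $N$.
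\end{itemize}

A \emph{profile} is a function of $(t,a,\theta)$ which is $2\pi$-periodic in $\theta$. We denote its mean in $\theta$ by $\langle\cdot\rangle$, and the primitive with zero mean by $\partial_\theta^{-1}$. For a function or a profile we write
\[
F=\cO(\lambda)\quad\text{if}\quad |D^jF|\lesssim\lambda\Lambda^j\ \text{ for all }j\geq0 .
\]
Given a positive function $g(t)$, we write $F=\cO_g(\lambda)$ if $F$ is supported in $|a|\leq1/\Lambda$ and $|D^jF|\lesssim\lambda\Lambda^jg(t)$ for all $j\geq 0$.

Dilating the variables by $\Lambda$ gives the following rules. Orders multiply in products. Composition with $\Id+\cO(1/\Lambda)$ preserves $\cO(\lambda)$. If $\lambda\leq1/\Lambda$, the flow up to time $1$ of a vector field which is $\cO(\lambda)$ is $\Id+\cO(\lambda)$. Finally, by the Sobolev embedding, $L^2$ bounds $\lambda\Lambda^j$ on all the derivatives imply $\cO(\lambda\Lambda^3)$. In particular $\PP$ maps $\cO(\lambda)$ into $\cO(\lambda\Lambda^3)$.

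\subsection{The two main propositions}

Given a path and a unit vector $\xi$, let $\Pi$ be the orthogonal projection onto $\xi^\perp$, and set
\[
k:=Y^{-T}\xi,\qquad \cT U:=Y^T(YU_t+2Y_tU).
\]
For $U\perp\xi$ and $b:=YU$, the equation $\Pi\cT U=0$ says that $b_t+Lb$ is parallel to $k$. Since $b\cdot k=0$, this gives
\begin{equation}\label{kb}
k_t=-L^Tk,\qquad b_t=-Lb+\mu k,\qquad \mu:=\frac{2\,k\cdot Lb}{|k|^2}.
\end{equation}

\begin{Definition}
A \emph{wave} consists of a unit vector $\xi$, a time $t_+\in[T_0/2,T)$, a continuous function $g:[0,T]\to(0,N^C]$ and a field $U^h(t,a)\perp\xi$, defined for $|a|\leq1/\Lambda$, with the following properties, where $b:=YU^h$.
\begin{enumerate}
\item[(W1)] $\Pi\cT U^h=0$, $\ |D^jU^h|\lesssim N^{C(j+1)}g$ for all $j$, and $|b|\,|k|=1$ at $(t_+,0)$.
\item[(W2)] For every profile $F=\cO_g(\lambda)$ with zero mean, the equation $\Pi\cT U=\Pi F$ has a solution $U=\cO_g(\lambda N^C)$ with zero mean and values in $\xi^\perp$.
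\item[(W3)] At each time, either $g(t)\leq\eps^{J+2}$ or $(k\cdot Lb)(t,0)\geq N^{-C}g(t)$.
\end{enumerate}
The \emph{frame} of the wave is $e_1^+:=b/|b|$, $e_2^+:=k/|k|$, $e_3^+:=e_1^+\wedge e_2^+$, taken at $a=0$. We put $c_+:=e_2^+\cdot Le_1^+$ and $\tau_+:=e_3^+\cdot Le_1^+$, taken at $(t_+,0)$.
\end{Definition}

The next definition describes a layer. The constant $c_0>0$ is fixed in Section \ref{Induction}.

\begin{Definition}
Let $A:=M^\alpha$ and $\tau:=c/\nu^2$, where
\begin{equation}\label{range}
c_0/2\leq c\leq2c_0,\qquad \tfrac14(\log M)^3\leq\nu\leq2(\log M)^3 .
\end{equation}
A path on $[0,T]$ has a \emph{layer} with parameters $(M,t_1,c,\nu)$ if $t_1\geq T_0/2$, $T=t_1+A^{-1/3}$, and the following holds for $|t-t_1|\leq A^{-1/3}$. First, $|H(t,0)|\leq A^{11/10}$. Second, there is a smooth direct orthonormal frame $(e_i(t))$ such that $m_{ij}:=e_i\cdot L(t,0)e_j$ and $o_{ij}:=e_i\cdot e_j'$ satisfy
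\[
\max\big(|m_{12}/A-1|,\ |m_{21}-c|,\ |o_{21}-c|,\ |m_{31}-\tau|,\ |o_{31}+\tau|\big)\leq1/M,
\]
while $|o_{32}|$ and the other $|m_{ij}|$ are at most $A^{1/10}$.
\end{Definition}

The first proposition turns a wave into a layer.

\begin{Proposition}\label{Add}
Consider a wave on a path $X$ of type $(N,J,K,\Gamma)$. There is a path $X^+$ on $[0,T]$, of type $(N_+,J+1,K+1/N,\Gamma^+)$ with $\Gamma_j^+=\Gamma_j\max(1,B_jN_+^{-1/2})$, such that for $j\leq J$ and $0\leq\beta'<1$,
\begin{gather}
\|\partial_t^j(X^+-X)(t)\|_{C^{0,\beta'}(\cF_0)}\leq\eps^{1-\beta'}\Lambda^{C+j},\label{E1}\\
|D^j(X^+-X)|\leq\eps^2\Lambda^{C+j}\quad\text{on the solid and for }|a|\geq2/\Lambda .\label{E2}
\end{gather}
If $g\leq\eps^{J+2}$ on an interval $[0,t']$, then \eqref{E2} holds for all $a$ when $t\leq t'$.

Suppose moreover that $t_++A_+^{-1/3}\leq T$ and that $\tau_+=c_+/\nu_+^2$, where $(c_+,\nu_+)$ satisfies \eqref{range} with $N$ in place of $M$. Then the restriction of $X^+$ to $[0,t_++A_+^{-1/3}]$ has a layer with parameters $(N,t_+,c_+,\nu_+)$.
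\end{Proposition}

The second proposition finds on a layer a wave which is negligible in the past.

\begin{Proposition}\label{Amplify}
Consider a path of type $(N,J,K,\Gamma)$ having a layer with parameters $(M,t_1,c,\nu)$, where $M^{J_0}\leq N\leq M^{24J}$. After restriction to a shorter interval $[0,T']$, it carries a wave such that $t_1<t_+\leq T'-A_+^{-1/3}$, $\ g\leq\eps^{J+2}$ on $[0,t_1]$, and $\tau_+=c_+/\nu_+^2$ with
\[
|c_+/c-1|\leq1/\log N,\qquad \tfrac14(\log N)^3\leq\nu_+\leq2(\log N)^3 .
\]
\end{Proposition}

\subsection{The induction}\label{Induction}

\noindent{\bf 1. The first wave.} The matrix $L(0,0)$ of $X_0$ is nonzero and has zero trace, so some unit vector $e_1$ is not an eigenvector of it. Let $t_+:=T_0/2$, and let $c_0$ be the length of the projection of $L(t_+,0)e_1$ onto $e_1^\perp$. It is bounded below as $T_0\to0$. Take $J=J_0$ and a large $N=N_0$. Complete $e_1$ into a direct orthonormal frame in which this projection equals $c_+e_2+\tau_+e_3$, with $c_+>0$ and $\tau_+=c_+(\log N_0)^{-6}$.

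Choose $\xi$ positively proportional to $Y(t_+,0)^Te_2$. Let $U^h$ solve $\Pi\cT U^h=0$, with a value at $t_+$ which is independent of $a$, positively proportional to $Y(t_+,0)^{-1}e_1$, and normalized as in (W1). Take $g:=1$. The coefficients of $\cT$ do not depend on $N_0$, so (W1) and (W2) hold. The function $k\cdot Lb/(|k||b|)$ has a bounded time derivative and equals $c_+$ at $(t_+,0)$. Hence (W3) holds if $T_0$ is small. Proposition \ref{Add} gives a path $X_1$ with a layer.

\smallskip
\noindent{\bf 2. The iteration.} For $n\geq1$ we apply Propositions \ref{Amplify} and \ref{Add} to $X_n$, with $M=N_{n-1}$, $N=N_n$ and $J=J_n$, and we call the result $X_{n+1}$. Here, for $n\geq0$,
\[
N_{n+1}:=N_n^{24J_n},\qquad J_{n+1}:=\begin{cases}J_n+1&\text{if }N_n\geq N_*(J_n+1),\\ J_n&\text{otherwise.}\end{cases}
\]
Thus the threshold conditions always hold, and $J_n\to\infty$. If $N_0$ is large, then $N_n\geq4^n$ and the sums $\sum1/N_n$ and $\sum1/\log N_n$ are small. So \eqref{standing} and the bounds on $c$ in \eqref{range} hold at every step. Let $t_n$ be the time of the layer of $X_n$. The sequence $(t_n)$ increases, while the intervals of definition $[0,t_n+N_{n-1}^{-\alpha/3}]$ decrease. Let $T_*:=\lim t_n\leq T_0$.

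\smallskip
\noindent{\bf 3. The limit.} Fix $j$ and $\beta'<1$. Since $J_n\to\infty$, the right-hand sides of \eqref{E1} and \eqref{E2} at step $n$ are at most $1/N_n$ for large $n$. Moreover, for $n\geq1$, \eqref{E2} holds at all points when $t\leq t_n$. Therefore $X_n$ converges in $C^\infty$ on the compact subsets of $[0,T_*)\times\overline{\cF_0}$ and of $[0,T_*]\times(\overline{\cF_0}\setminus\{0\})$, and on $[0,T_*]\times\cS_0$. It also converges in $C^\infty([0,T_*];C^{0,\beta'}(\cF_0))$.

On $[0,T_*)$ the limit $X$ is a path, as a $C^\infty$ limit of volume-preserving diffeomorphisms is again one. Its residual vanishes by (P3), so it is the flow of a smooth solution, by Lemma \ref{LemRes}. If $J_0$ is large in terms of $\beta$ and $j_0$, the bound $1/N_n$ holds for all $n\geq0$ when $\beta'=\beta$ and $j\leq j_0+1$. Taking $N_0$ large, we obtain (i) and (iii).

The body stays in $\mathcal K$. Finally, by \eqref{E2} and (P1), the matrices $L(t_n,0)$ of $X$ and of $X_n$ differ by at most $1$. For the latter, $m_{12}-m_{21}\geq N_{n-1}^\alpha/2$. This proves (ii), and Theorem \ref{Main} is reduced to the two propositions.

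\section{Formal identities}\label{Formal}

\subsection{Linearization of the residual}

Let $h=(\delta,w)$, where $\delta(t)\in\R^6$ and $w(t)\in\mathcal H$ are smooth. We extend $w$ by $0$ on $\cS_0$, and we let $\exp w(t)$ be the time-one flow of the field $w(t,\cdot)$, with $t$ frozen. We set
\[
X[h]:=\Psi_{q+\delta}\circ\Xi\circ\exp w,\qquad y:=Yw+\partial_q\Psi_q(\Xi)\,\delta .
\]
Thus $y$ is the first variation of $X[h]$. We write $\|y\|^2:=\int_\Omega\rho|y|^2da$.

\begin{Proposition}\label{Lin}
The derivative of $h\mapsto R(X[h])$ at $0$ is the operator $\cL$ given by
\begin{align*}
(\cL h)^\cF&=\PP\,Y^T(y_{tt}-H^Ty),\\
(\cL h)^\cS&=\int_\Omega\rho\,\Big(\partial_q\Psi^Ty_{tt}+\big(\partial_q^2\Psi\,\delta+\nabla\partial_q\Psi\,\nabla\Xi\,w\big)^TX_{tt}\Big)\,da,
\end{align*}
where the derivatives of $\Psi$ are taken at $(q,\Xi)$. If (P2) holds and $h(0)=h(T)=0$, then
\begin{equation}\label{coercive}
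-\int_0^T(\cL h,h)_{\R^6\times\mathcal H}\,dt\geq\frac12\int_0^T\|y_t\|^2\,dt .
\end{equation}
\end{Proposition}
\begin{proof}
The variation of $Y^TX_{tt}$ is
\[
\nabla y^TX_{tt}+Y^Ty_{tt}=\nabla(y\cdot X_{tt})-Y_{tt}^Ty+Y^Ty_{tt}.
\]
This gives the first formula, and the second is the chain rule. Pairing with $h$ and integrating by parts in time, the left-hand side of \eqref{coercive} becomes
\[
\int_0^T\Big(\|y_t\|^2+\int_{\cF_0}Yw\cdot HYw\,da+E\Big)dt .
\]
Here $E$ collects $\int(\partial_q\Psi\,\delta)\cdot HYw$ and the terms which contain $X_{tt}$. These integrals involve only labels $|a|\geq d_0$, for which $H$ is bounded in terms of $K$. The solid part of $\|y\|$ controls $|\delta|$, so $\|y\|$ controls $\|Yw\|_{L^2}$ as well. Also $\nabla\Xi\,w=(\nabla\Psi)^{-1}Yw$. By (P2), the last two terms are therefore bounded below by $-C_K\|y\|^2$, where $C_K$ depends only on $K$, the geometry and $\rho$. As $\int_0^T\|y\|^2\leq T^2\int_0^T\|y_t\|^2$, \eqref{coercive} follows for $T_0$ small.
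\end{proof}

\subsection{Oscillating paths}

For a profile $F$ we put $F^\eps(t,a):=F(t,a,\xi\cdot a/\eps)$. Let $\bar X$ be a path, with associated objects $\bar Y$ and $\bar\cT$, whose particles with $|a|\leq d_0$ avoid $\mathcal K$. Let $U\perp\xi$ and $\pi$ be a vector and a scalar profile, with zero mean and support in $|a|\leq d_0$. We define
\begin{gather}
W:=U-\eps\curl_a(\xi\wedge\partial_\theta^{-1}U),\qquad \vartheta:=-\div_a\partial_\theta^{-1}U,\qquad \cQ:=(W\cdot\nabla_a+\vartheta\,\partial_\theta)(\bar YW),\nonumber\\
R^m:=R(\bar X)+\big(\PP\langle\bar Y^T\cQ\rangle,0\big),\qquad
R^o:=\bar\cT W+\bar Y^T(\cQ-\langle\cQ\rangle)+\xi\,\partial_\theta\pi+\eps\nabla_a\pi .\label{Rmo}
\end{gather}
Observe that no negative power of $\eps$ occurs in these formulas.

\begin{Proposition}\label{Osc}
The field $W^\eps$ is divergence-free. Its flow is $\varphi=\Id+G^\eps$, where $a+G$ is the first component of the flow of $(W,\vartheta)$ in the variables $(a,\theta)$. The path $X^+:=\bar X\circ\varphi$ satisfies
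\begin{gather}
X_t^+=(\bar X_t+\bar YW)^\eps\circ\varphi,\qquad X^+_{tt}=(\bar X_{tt}+\bar YW_t+2\bar Y_tW+\cQ)^\eps\circ\varphi,\label{acc}\\
R^\cF(X^+)=\PP\Big(\nabla\varphi^T\big((R^m)^\cF+R^o\big)^\eps\circ\varphi\Big),\qquad R^\cS(X^+)=(R^m)^\cS.\label{newres}
\end{gather}
\end{Proposition}
\begin{proof}
As $U\perp\xi$, we have $\xi\cdot W=\eps\vartheta$ and $\div_aW+\partial_\theta\vartheta=0$. Hence $\div W^\eps=0$, and $W^\eps\cdot\nabla F^\eps=(W\cdot\nabla_aF+\vartheta\,\partial_\theta F)^\eps$ for every profile $F$. Moreover the flow of $(W,\vartheta)$ preserves $\xi\cdot a-\eps\theta$. This gives the form of $\varphi$, and \eqref{acc} follows from the chain rule.

Multiply the second bracket in \eqref{acc} by $\bar Y^T$. The result differs from $((R^m)^\cF+R^o)^\eps$ by a gradient, because $(\xi\,\partial_\theta\pi+\eps\nabla_a\pi)^\eps=\nabla(\eps\pi^\eps)$. The pull-back of a gradient by $\varphi$ is a gradient, whence the first identity in \eqref{newres}. For the second, change variables by $\varphi$ in the definition of $R^\cS$, and use that $\partial_q\Psi(\bar\Xi)$ vanishes for $|a|\leq d_0$.
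\end{proof}

\section{Proofs of the results of Section \ref{Skeleton}}\label{Proofs}

\subsection{Two regularity lemmas}

In this subsection the path has type $(N,J,K,\Gamma)$. By (P1) and $\det Y=1$, the derivatives of order $j$ of $Y^{\pm1}$, $L$ and $H$ are $O(N^{C+j})$.

\begin{Lemma}\label{Pointwise}
Fix $a\in\cF_0$ and $t_1\in[T_0/2,T]$. Let $\Pi$ be the orthogonal projection onto a plane, and let $H^\sharp$ be $H$ or $H^T$. For $F\in L^2(0,t_1)$, the problem
\[
\Pi\,Y^T\big((Yv)''-H^\sharp Yv\big)=\Pi F,\qquad v=\Pi v,\qquad v(0)=v(t_1)=0,
\]
has a unique solution. It satisfies $\|v\|_{H^2(0,t_1)}\lesssim N^C\|F\|_{L^2(0,t_1)}$, and the factor $N^C$ can be omitted if $|a|\geq d_0$.
\end{Lemma}
\begin{proof}
With $y=Yv$, the associated quadratic form is $\int(|y'|^2+Hy\cdot y)\,dt$. By (P2) it is at least $\frac12\int|y'|^2dt$. The Lax--Milgram lemma gives the solution and its $H^1$ bound. The equation then gives $v''$, since $\Pi Y^TY\Pi\geq|Y^{-1}|^{-2}$ on the plane. The constants are polynomial in the bounds for $Y$, $Y_t$ and $Y_{tt}$.
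\end{proof}

\begin{Lemma}\label{Global}
Let $F=(F^\cF,F^\cS)=\cO(\lambda)$, with $F^\cF(t)\in\mathcal H$. There is a solution $h=\cO(\lambda\Lambda^C)$ of $\cL h=F$ with $h(0)=h(T)=0$.
\end{Lemma}
\begin{proof}
{\bf 1. Time derivatives.} We can write $\cL h=\mathcal M_2h''+\mathcal M_1h'+\mathcal M_0h$. The $\mathcal M_i(t)$ are bounded operators on $\R^6\times\mathcal H$, whose derivatives of order $j$ are $O(N^{C+j})$, and $(\mathcal M_2h,h)=\|y\|^2\geq N^{-C}|h|^2$. By \eqref{coercive} and the Lax--Milgram lemma there is a unique solution in $H^1_0(0,T;\R^6\times\mathcal H)$, with norm at most $N^C\|F\|_{L^2}$. Put $|h|_m:=\|h\|_{H^{m+2}(0,T;L^2)}$. Solving the equation for $h''$ and differentiating it in time, we find
\begin{equation}\label{timeest}
|h|_m\lesssim N^C\sum_{i\leq m}\Lambda^{m-i}\,\|F\|_{H^i(0,T;L^2)} .
\end{equation}
In particular $\delta=\cO(\lambda\Lambda^C)$. Moving the terms in $\delta$ to the right-hand side, we are left with
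\begin{equation}\label{fluid}
\PP\cB w=\PP\tilde F,\qquad \cB w:=Y^T\big((Yw)_{tt}-H^TYw\big),\qquad \tilde F=\cO(\lambda\Lambda^C).
\end{equation}
The operator $\cB$ contains no space derivative. Since \eqref{coercive} holds in particular for $\delta=0$, the estimate \eqref{timeest} is also valid for the problem \eqref{fluid}, with any right-hand side. Let $\lambda'$ be the order of $\tilde F$ in \eqref{fluid}, multiplied by $\Lambda$. We shall prove that
\begin{equation}\label{goal}
|\nabla^jw|_m\lesssim\lambda'\Lambda^{m+j}\qquad\text{for all }j,m .
\end{equation}
The Sobolev embedding then concludes the proof.

\smallskip
\noindent{\bf 2. Interior and tangential derivatives.} Let $d$ be the distance to $\partial\cF_0$. Fix a thin collar of $\partial\cF_0$, contained in $\{|a|\geq d_0\}$, where we write $n=-\nabla d$. There is a finite family of smooth fields $Z\in\mathcal H$ which span $\R^3$ outside the collar and which, together with $n$, span $\R^3$ in it. Indeed one may take the fields $\nabla d\wedge\nabla(\chi_1a_i)$ and $\curl(\chi_2\,\mathbf e_i\wedge a)$, where $(\mathbf e_i)$ is the canonical basis, $\chi_1$ is a cut-off near the boundary and $\chi_2\in C_c^\infty(\cF_0)$.

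Regard $w$ as a vector field and $\cB w$, $\tilde F$ as $1$-forms. The Lie derivative along $Z$ preserves the divergence-free tangent fields, and it preserves the gradients. Let $w_j$ be any $j$-fold Lie derivative of $w$ along fields of the family. It vanishes at $t=0$ and $t=T$, and solves \eqref{fluid} with a new right-hand side. This consists of a $j$-fold Lie derivative of $\tilde F$ and of terms $\cB_iw_{j-i}$, $1\leq i\leq j$, where $\cB_i$ is obtained by differentiating $i$ times the coefficients of $\cB$. Difference quotients along the flows of the $Z$ justify this computation.

If $|w_{j'}|_m\lesssim\lambda'\Lambda^{m+j'}$ for all $j'<j$ and all $m$, then the terms $\cB_iw_{j-i}$ are $O(N^C\lambda'\Lambda^{m+j-1})$ in $H^m(0,T;L^2)$. As $N^C\leq\Lambda$, \eqref{timeest} gives $|w_j|_m\lesssim\lambda'\Lambda^{m+j}$. This proves \eqref{goal} outside the collar, and in the collar for the derivatives along the $Z$.

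\smallskip
\noindent{\bf 3. Normal derivatives.} In the collar we argue by induction on the total order $j$, then on the number $l\geq1$ of normal derivatives, then on $m$. Let $\mathcal D$ be a product of $j-1$ derivatives among $\partial_n$ and the $Z$, of which $l-1$ are normal, and let $v:=\partial_n\mathcal Dw$. We apply $\mathcal D$ to the equations
\[
\div w=0,\qquad \curl(\cB w-\tilde F)=0 .
\]
This expresses $n\cdot v$ and $n\wedge\cB v$ through three kinds of terms.
\begin{itemize}
\item Derivatives of $\tilde F$ of order at most $j$.
\item Derivatives of $w$ of order $j$ with at most $l-1$ normal derivatives, to which $\cB$ is applied in the case of $n\wedge\cB v$. By (P2) their coefficients are bounded independently of $N$.
\item Derivatives of $w$ of order $j-i$, $i\geq1$, with at most two time derivatives and with coefficients $O(N^{C+i})$.
\end{itemize}
The bound for $n\cdot v$ follows at once. The projection of $v$ onto $n^\perp$ then solves, at each $a$, the problem of Lemma \ref{Pointwise} on $[0,T]$, with a right-hand side which has already been estimated. The solution operator of that problem is smooth in $a$, so this holds in the sense of distributions and presupposes no regularity of $v$. Since $|a|\geq d_0$, Lemma \ref{Pointwise} loses no power of $N$, and $|v|_0\lesssim\lambda'\Lambda^j$. We finally differentiate the equation in time. The highest order coefficients are again bounded independently of $N$, and in the other terms a factor $N^C$ is compensated by a factor $1/\Lambda$. This proves \eqref{goal}.
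\end{proof}

\subsection{Proof of Proposition \ref{Add}}\label{ProofAdd}

\noindent{\bf 1. First approximation.} Let $0\leq\chi\leq1$ be smooth, equal to $1$ for $|a|\leq1/2$ and to $0$ for $|a|\geq1$. Let $f$ be an odd $2\pi$-periodic function such that
\begin{equation}\label{saw}
f'(0)=1,\qquad -1/\Lambda\leq f'\leq1,\qquad |f^{(j)}|\lesssim\Lambda^j .
\end{equation}
To obtain it, take for $f'$ an even bump supported in $|\theta|\leq1/\Lambda$, minus its mean, suitably normalized. We set
\[
U_0:=\eps A_+\,\chi(\Lambda a)f(\theta)\,U^h(t,a),\qquad \pi_0:=-\partial_\theta^{-1}(\xi\cdot\cT U_0).
\]
Both are $\cO_g(\eps\Lambda^C)$, and $\cT U_0+\xi\,\partial_\theta\pi_0=0$. Interpolating between (P3) and (P1), we have $\|R(X)\|_{H^j}\lesssim\eps^{5/2}N^{C+j}$, so that $R(X)=\cO(\eps^2)$.

To a triple $(h,U,\pi)$ we associate the residuals \eqref{Rmo}, with $\bar X=X[h]$. For $(0,U_0,\pi_0)$ we have just obtained
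\begin{equation}\label{lam}
R^m=\cO(\lambda),\qquad R^o=\cO_g(\lambda),
\end{equation}
with $\lambda=\eps^2\Lambda^C$.

\smallskip
\noindent{\bf 2. Corrections.} Suppose that $(h,U,\pi)$ satisfies \eqref{lam} with some $\lambda$ no larger than this first value, and that
\begin{equation}\label{sizes}
h=\cO(\eps^2\Lambda^C),\qquad (U-U_0,\pi-\pi_0)=\cO_g(\eps^2\Lambda^C).
\end{equation}
Using Lemma \ref{Global} and (W2), we solve
\[
\cL h'=-R^m,\qquad \Pi\cT U'=-\Pi R^o,\qquad \partial_\theta\pi'=-\xi\cdot(R^o+\cT U').
\]
Here $\cL$ and $\cT$ are those of the fixed path $X$. Note that $R^o$ has zero mean. We get $h'=\cO(\lambda\Lambda^C)$ and $(U',\pi')=\cO_g(\lambda\Lambda^C)$. Let us estimate the residuals of $(h+h',U+U',\pi+\pi')$.

By Taylor's formula and the rules for $\cO$,
\[
R(X[h+h'])-R(X[h])-\cL h'=\cO(\eps^2\lambda\Lambda^C).
\]
Since $U=\cO_g(\eps\Lambda^C)$, the quadratic term $\bar Y^T\cQ$ changes by $\cO_g(\eps\lambda\Lambda^C)$. The terms $\cT U'+\xi\,\partial_\theta\pi'$ cancel the former $R^o$. What remains in $R^o$ comes from $\eps\nabla_a\pi'$, from the term $\eps\curl_a$ in $W$, from $(\bar\cT-\cT)U'$, and from the change of $\bar\cT$ applied to $W$. Each of these is $\cO_g(\eps\lambda\Lambda^C)$.

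Thus \eqref{lam} holds with $\lambda$ replaced by $\eps\Lambda^C\lambda\leq\eps^{1/2}\lambda$. The exponents $C$ are the same at each repetition, and \eqref{sizes} is preserved. After a number of repetitions which depends only on $J$, we reach \eqref{lam} with
\[
\lambda=\lambda_J:=\eps^{130(J+1)} .
\]

\smallskip
\noindent{\bf 3. Smoothing.} This step prevents the constants in (P1) from deteriorating along the induction. Let $S$ be the following operator: extend the function, in $t$ and if necessary in $a$, by Stein's operator \cite{Stein}; then convolve in all the variables, at scale $\eps$, with a fixed Schwartz kernel whose Fourier transform is $1$ near $0$. If $F=\cO(1)$, then $F-SF=\cO((\eps\Lambda)^m)$ for every $m$. We replace $\delta$, $w$ and $U$ by
\[
S\delta-(S\delta)|_{t=0},\qquad \PP Sw-(\PP Sw)|_{t=0},\qquad \chi(\Lambda a/2)\,SU ,
\]
and we keep the same names. They are modified by $\cO(\eps^m)$, for every $m$. We still have $h(0)=0$, $w\in\mathcal H$, $U\perp\xi$ and $\langle U\rangle=0$. Now $U$ is supported in $|a|\leq2/\Lambda$, and $R^m,R^o=\cO(\lambda_J)$. We define $X^+:=X[h]\circ\varphi$ as in Proposition \ref{Osc}, that is,
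\[
q^+=q+\delta,\qquad \Xi^+=\Xi\circ\exp w\circ\varphi .
\]

Let $B_j$ denote constants which depend only on $j$, the geometry and $T_0$, and not on $J$ or $\Gamma$. Before smoothing, $\delta$, $w$ and $U$ were bounded by $1$. Hence their derivatives of order $j$ are now bounded by $B_j\eps^{-j-2}$. The fields $w$ and $(W,\vartheta)$ have $C^1$ norm at most $1$, and their derivatives of order $j\geq2$ are at most $B_j\eps^{-5(j-1)}$. By Gronwall's lemma and Fa\`a di Bruno's formula, the derivatives of order $j\geq1$ of their flows are at most $B_j\eps^{-5(j-1)}$. It follows that $|D^j\varphi|\leq B_j\eps^{-6j}$, then $|D^j(\exp w\circ\varphi)|\leq B_j\eps^{-11j}$, and finally
\[
|D^jq^+|+|D^j\Xi^+|\leq B_j\Gamma_j\,\eps^{-12j}\leq B_jN_+^{-1/2}\,\Gamma_jN_+^j .
\]
This is (P1), and this last inequality defines the $B_j$ of \eqref{standing}. By \eqref{newres}, the residual of $X^+$ is $O(\eps^{-6}\lambda_J)$ in $L^2$. This is less than $\eps^{120(J+1)}=N_+^{-5(J+1)}$, which is (P3).

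\smallskip
\noindent{\bf 4. Distance to $X$.} We have $X[h]-X=\cO(\eps^2\Lambda^C)$ and $G=\cO(\eps\Lambda^C)$. Therefore
\[
X^+=X+\cO(\eps^2\Lambda^C)+\tilde G^\eps ,
\]
where the profile $\tilde G=\cO(\eps\Lambda^C)$ is supported in $|a|\leq2/\Lambda$. Time derivatives do not act on the phase $\xi\cdot a/\eps$, so \eqref{E1} follows by interpolation between $C^0$ and $C^1$. The estimate \eqref{E2} is immediate. If $g\leq\eps^{J+2}$ on $[0,t']$, then on this interval $U$, $G$ and $\tilde G$ are $\cO(\eps^{J+2}\Lambda^C)$, and \eqref{E2} holds for all $a$ and $j\leq J$. The first two bounds of (P2) follow, with $K+1/N$.

\smallskip
\noindent{\bf 5. The Hessian of the pressure.} By \eqref{sizes} and \eqref{kb}, the two brackets in \eqref{acc} are
\[
X_t+\eps A_+\chi f\,b+\cO(\eps^2\Lambda^C)\qquad\text{and}\qquad X_{tt}+\eps A_+\chi f\,\mu k+\cO(\eps^2\Lambda^C),
\]
where $\chi$ stands for $\chi(\Lambda a)$. We substitute $\theta=\xi\cdot a/\eps$, take the gradient, and multiply on the right by $\bar Y^{-1}$. This gives
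\begin{align}
L^+\circ\varphi^{-1}&=L+A_+\chi f'(\xi\cdot a/\eps)\;b\otimes k+O(\eps\Lambda^C),\label{Lplus}\\
H^+\circ\varphi^{-1}&=H+A_+\chi f'(\xi\cdot a/\eps)\;\mu\,k\otimes k+O(\eps\Lambda^C).\label{Hplus}
\end{align}
If $g(t)\leq\eps^{J+2}$, the middle term of \eqref{Hplus} is $O(\eps)$. Otherwise we use (W3). By (W1), $k\cdot Lb$ varies by $O(N^Cg/\Lambda)$ on $|a|\leq1/\Lambda$, so $\mu\geq0$ on the support of $\chi$. By \eqref{saw}, the middle term is then bounded below, as a quadratic form, by $-A_+N^C/\Lambda\geq-N^{-2}$. This completes the proof of (P2).

\smallskip
\noindent{\bf 6. The new layer.} The flow of $(W,\vartheta)$ moves the point $(0,0)$ by $O(\eps\Lambda^C)$. Hence both $\varphi(t,0)$ and $\xi\cdot\varphi(t,0)/\eps$ are $O(\eps\Lambda^C)$. From \eqref{Lplus} and \eqref{Hplus} we infer that, at $a=0$,
\[
L^+=L+A_+|b||k|\;e_1^+\otimes e_2^++O(\eps\Lambda^C),\qquad |H^+|\leq N^CA_+ .
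\]
By \eqref{kb},
\[
e_2^+\cdot(e_1^+)'=e_2^+\cdot Le_1^+,\qquad e_3^+\cdot(e_1^+)'=-e_3^+\cdot Le_1^+ .
\]
Moreover $L$ and the time derivatives of $L$, of the $e_i^+$ and of $\log(|b||k|)$ are at most $N^C$. So on $|t-t_+|\leq A_+^{-1/3}$ the quantities $|b||k|$, $e_2^+\cdot Le_1^+$ and $e_3^+\cdot Le_1^+$ are within $N^CA_+^{-1/3}\leq N^{-2}$ of $1$, $c_+$ and $\tau_+$. All the conditions for a layer follow, with the frame $(e_i^+)$. \qed

\subsection{Proof of Proposition \ref{Amplify}}

We set
\[
\sigma:=\sqrt{A\tau},\quad \eta:=\sqrt{\tau/A},\quad x:=\sigma(t-t_1),\quad x_+:=(\log N)^3 .
\]
Note that $A\leq N$, $A_+\geq A^2$ and $x_+\geq4\nu$. Let $t_+$ and $T'$ correspond to $x=x_+$ and $x=2x_+$. Since $\log N\leq24J\log M$, the quantities $\nu$, $1/\tau$ and $x_+$ are $O((\log M)^C)$. Hence $T'\leq T$, and $T'-t_+\geq A^{-1/2}\geq A_+^{-1/3}$. We write $O_*$ for any quantity which is $O((\log M)^C/M)$.

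We choose $\xi$ positively proportional to $Y(t_1,0)^Te_3(t_1)$. In Steps 1 to 3 we work at $a=0$, and we multiply $k$ by a constant so that $k(t_1)=e_3(t_1)$. This constant lies between $N^{-C}$ and $N^C$. In the frame $(e_i)$, the equations \eqref{kb} read
\begin{equation}\label{comp}
\frac{dk_i}{dt}=-\sum_j(m_{ji}-o_{ji})k_j,\qquad \frac{db_i}{dt}=-\sum_j(m_{ij}+o_{ij})b_j+\mu k_i .
\end{equation}

\smallskip
\noindent{\bf 1. The past.} For $U=v_t$ and $y=Yv$ we have $\cT U=Y^T(y_{tt}-Hy)$ and $YU=y_t-Ly$. By Lemma \ref{Pointwise}, applied after subtracting a linear function of time, there is a solution $v\perp\xi$ of $\Pi\cT v_t=0$ on $[0,t_1]$ with $y(0)=0$ and $y(t_1)=e_2(t_1)$. For every field $\tilde y\perp k$ with $\tilde y(0)=0$,
\begin{equation}\label{DtN}
y_t(t_1)\cdot\tilde y(t_1)=\int_0^{t_1}(y_t\cdot\tilde y_t+\tilde y\cdot Hy)\,dt .
\end{equation}
Let $I:=\|y_t\|_{L^2(0,t_1)}$. The choice $\tilde y=y$ gives $y_t(t_1)\cdot e_2\geq I^2/2$.

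Let $s:=A^{-3/4}$. On $[t_1-s,t_1]$, as long as $|k|\leq2$, \eqref{comp} gives $|k_1|\lesssim A^{1/10}s$. Hence $|k_t|=|L^Tk|\lesssim A^{11/10}s=A^{-2/5}/s$. So $k$ stays close to $e_3(t_1)$ on the whole of this interval. For $i=1,2$, take for $\tilde y$ the projection of $e_i(t_1)$ onto $k(t)^\perp$, multiplied by $\max(0,1+(t-t_1)/s)$. On its support we have $|\tilde y_t|\lesssim1/s$, $|y|\leq1+s^{1/2}I$ and $|H|\leq s^{-2}$. Then \eqref{DtN} gives
\[
|y_t(t_1)\cdot e_i|\lesssim s^{-1/2}I+s^{-1}.
\]
The case $i=2$ shows that $I\lesssim s^{-1/2}$, and therefore $|y_t(t_1)\cdot e_i|\lesssim A^{3/4}$. Consequently the solution $b:=-(y_t-Ly)$ of \eqref{kb} satisfies
\begin{equation}\label{init}
A/2\leq b_1(t_1)\leq2A,\qquad -A^{1/10}\leq-b_2(t_1)\lesssim A^{3/4}.
\end{equation}
We continue it as a solution of \eqref{kb} up to $T'$.

\smallskip
\noindent{\bf 2. Amplification.} For $0\leq x\leq2x_+$ we write
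\[
k=(\eta\kappa_1,\kappa_2,\kappa_3),\qquad b=(V,\eta V_2,\eta V_3)
\]
in the frame $(e_i)$, and primes now denote derivatives in $x$. Using $A\eta=\sigma$ and $\eta\sigma=\tau$, we get from \eqref{comp}
\[
\kappa_1'=-2\kappa_3+O_*|\kappa|,\qquad \kappa_2'=-\kappa_1+O_*|\kappa|,\qquad \kappa_3'=O_*|\kappa| .
\]
The unperturbed system is nilpotent, so its propagator is $O(x_+^2)$. Hence
\[
(\kappa_1,\kappa_2,\kappa_3)=(-2x,x^2,1)+O_*,\qquad |k|^2=1+x^4+O_* .
\]
The relation $b\cdot k=0$ gives $V_3=-(\kappa_1V+\kappa_2V_2)/\kappa_3$. Up to errors $O_*(|V|+|V_2|)$, we then have
\begin{equation}\label{Vsys}
k\cdot Lb=-2\tau xV_2+(cx^2+\tau)V,\qquad V'=-V_2,\qquad \tau V_2'=-2cV+\mu x^2 .
\end{equation}
As long as $V>0$, the function $z:=-V_2/V$ thus satisfies $V'/V=z+O_*(1+|z|)$ and
\begin{equation}\label{Riccati}
z'=\frac{2\nu^2-2x^2-4x^3z}{1+x^4}-z^2+O_*(1+z^2).
\end{equation}
By \eqref{init}, $-1\leq z(0)\leq A^{1/3}$.

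On $[0,1]$, \eqref{Riccati} gives $z'\geq\nu^2/2$ when $-1\leq z\leq\nu/2$, and $z'\leq-z^2/4$ when $z\geq2\nu$. So $V$ does not vanish, $-1\leq z\leq A^{1/3}$, and
\[
\nu/2\leq z\leq2\nu\qquad\text{on }[1/4,1].
\]

For $x\geq1$ we put $\zeta:=x^2z+x$. Then \eqref{Riccati} becomes
\[
(1+x^{-4})(x^2\zeta'+\zeta^2)=2\nu^2+4\zeta x^{-3}-2x^{-2}+O_*(1+\zeta^2).
\]
We have $\zeta(1)\in[\nu/2,3\nu]$. Also $\zeta'>0$ when $\zeta=\nu/2$, and $\zeta'<0$ when $\zeta=3\nu$. So $\zeta$ stays in $[\nu/2,3\nu]$. If $x\geq2$ and $\zeta\leq1.3\,\nu$, then
\[
x^2\zeta'\geq\Big(\frac{32}{17}-1.69\Big)\nu^2-O(\nu)\geq\frac{\nu^2}{10}.
\]
As $\int_2^4x^{-2}dx=1/4$ and $\nu$ is large, we conclude that
\begin{equation}\label{zeta}
1.3\,\nu\leq\zeta\leq3\nu\qquad\text{on }[4,2x_+].
\end{equation}

In particular $-1/x\leq z\leq3\nu/x^2$ for $x\geq1$. Integrating $V'/V$, we obtain
\begin{equation}\label{growth}
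\begin{gathered}
V(1)\geq e^{\nu/4}V(1/4),\qquad V(x)\lesssim V(x_+)\ \text{ for }x_+\leq x\leq 2x_+,\\
V(x_1)\lesssim x_+V(x_2)\ \text{ for }0\leq x_1\leq x_2\leq2x_+ .
\end{gathered}
\end{equation}
Finally $V\leq|b|\leq2V$ throughout, because $\eta|z|\leq A^{-1/7}$.

\smallskip
\noindent{\bf 3. The new parameters.} By \eqref{Vsys}, for $x\geq1/4$,
\begin{equation}\label{sign}
k\cdot Lb=V\,(2\tau xz+cx^2+\tau+O_*)\geq\tau V/2 .
\end{equation}
Indeed $z\geq0$ on $[1/4,1]$, whereas $xz\geq-1$ for $x\geq1$, and $c=\nu^2\tau$. At $x=x_+$ we have $|b|=V(1+O_*)$ and $xz=\zeta/x-1=O(1)$. Hence $c_+=c\,(1+O(x_+^{-2}))$.

Next, $\tau_+=(b\wedge k)\cdot Lb/(|b|^2|k|)$. At $x=x_+$ we have $V_3/V=2x+x^2z+O_*$, and therefore
\begin{align*}
b\wedge k&=V\big(-\eta\,(z+2x^3+x^4z+O_*),\ -1+O_*,\ x^2+O_*\big),\\
Lb&=V\big(-A\eta\,(z+O_*),\ c+O_*,\ \tau+O_*\big).
\end{align*}
Since $A\eta^2=\tau$, we obtain
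\[
|k|\,\tau_+=\tau(z^2+2x^3z+x^4z^2+x^2)-c+O_*=\tau(z^2+\zeta^2)-c+O_* .
\]
Here $|z|\leq1$. By \eqref{zeta} and $\tau\nu^2=c$, it follows that $0.6\,c\leq x_+^2\tau_+\leq9c$. Hence $\tau_+=c_+/\nu_+^2$ with $x_+/4\leq\nu_+\leq2x_+$, as required.

\smallskip
\noindent{\bf 4. The weight.} We return to $k=Y^{-T}\xi$, and multiply $b$ by the positive constant which makes $|b||k|=1$ at $(t_+,0)$. We define $g(t):=|b(t,0)|$ for $t\geq t_1$, and $g(t):=g(t_1)$ for $t\leq t_1$. By \eqref{growth},
\begin{equation}\label{mono}
g\leq N^C,\qquad g(t')\leq Ng(t)\quad\text{for }t'\leq t .
\end{equation}
For $x\leq1/4$, and in particular for $t\leq t_1$, \eqref{growth} and \eqref{range} give
\[
g\leq N^Ce^{-\nu/4}\leq N^C\exp\big(-(\log M)^3/16\big)\leq\eps^{J+2},
\]
because $\log N\leq24J\log M$. Together with \eqref{sign}, this proves (W3).

\smallskip
\noindent{\bf 5. The propagator.} Let $\tilde b\perp k$ be another solution of \eqref{kb} at $a=0$. Write $\tilde b=\gamma_1b+\gamma_2e_3^+$, with $e_3^+$ as in the frame of the wave. As $L$ has zero trace, $\det(k,b,\tilde b)$ is constant, so $\gamma_2|b||k|$ is constant. Moreover \eqref{kb} gives $|d\gamma_1/dt|\leq N^C|\gamma_2|/|b|$. For $t_1\leq t'\leq t$ we deduce, using \eqref{mono},
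\[
|\tilde b(t)|\leq N^C|\tilde b(t')|\Big(\frac{g(t)}{g(t')}+\frac{g(t')}{g(t)}+\int_{t'}^t\frac{g(t)g(t')}{g(t'')^2}\,dt''\Big)\leq N^C|\tilde b(t')|\,\frac{g(t)}{g(t')}.
\]
Thus the propagator from $t'$ to $t$ of the equation $\Pi\cT U=0$ on $\xi^\perp$ is bounded by $N^Cg(t)/g(t')$ at $a=0$. For $|a|\leq1/\Lambda$, the coefficients of this equation differ from their values at $0$ by at most $N^C/\Lambda$. By Duhamel's formula and Gronwall's lemma, applied to $U/g$, the same bound holds for all such $a$.

\smallskip
\noindent{\bf 6. Proof of (W1) and (W2).} Let $F=\cO_g(\lambda)$. For each $(a,\theta)$ we solve $\Pi\cT v_t=\Pi F$ on $[0,t_1]$ with $v(0)=v(t_1)=0$, by Lemma \ref{Pointwise}. We put $U:=v_t$, and continue $U$ as a solution of $\Pi\cT U=\Pi F$ on $[t_1,T']$. The weight $g$ is constant on $[0,t_1]$, and Step 5 applies on $[t_1,T']$. Hence $|U|\lesssim\lambda N^Cg$.

The derivatives of $U$ in $(a,\theta)$ solve the same problem, with additional sources which involve lower order derivatives. Each differentiation thus costs at most a factor $\Lambda$ when it falls on $F$, and $N^C\leq\Lambda$ otherwise. The time derivatives are given by the equation. The construction is linear and pointwise in $(a,\theta)$, and its coefficients do not depend on $\theta$. So it preserves the support and the zero mean. This proves (W2).

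To define $U^h$ we proceed in the same way with $F=0$, taking for $v(t_1,a)$ the vector $v(t_1,0)$ of Step 1, with the sign and the normalization chosen above. By \eqref{init}, this vector is at most $N^Cg(t_1)$. Each derivative now costs at most a factor $N^C$, which is (W1). \qed

\section{Proof of Corollary \ref{Cor}}\label{SecCor}

Data of class $C^\infty$ generate a $C^\infty$ solution for a short time. This follows from Theorem \ref{TGST} and the usual persistence of regularity. Indeed, the transport equation for the vorticity and the div-curl estimate on $\cF(t)$, which is uniform away from collisions \cite{GST}, bound each norm $C^{\lambda+1,\beta}$ for as long as the $C^{1,\beta}$ norm is bounded.

A constant field tangent to $\partial\Omega$ is zero. So if $u_0\neq0$, its gradient is nonzero at some point of $\cF_0$, and Theorem \ref{Main} applies. If $u_0=0$, we first add to it a small nonzero divergence-free field with compact support in $\cF_0$. This proves the first assertion.

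Finally, if $(\ell,r,u)$ is a solution, so is $\gamma\,(\ell,r,u)(\gamma t)$ for every $\gamma>0$. Applying this to a solution given by Theorem \ref{Main}, and letting $\gamma\to0$, we obtain the second assertion. \qed

\end{document}
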